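\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\theoremstyle{definition}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbf{C}}
\newcommand{\F}{\mathbf{F}}
\newcommand{\Q}{\mathbf{Q}}
\newcommand{\R}{\mathbf{R}}
\newcommand{\Z}{\mathbf{Z}}
\newcommand{\X}{\mathbf{X}}
\newcommand{\Ac}{\mathcal{A}}
\newcommand{\Fc}{\mathcal{F}}
\newcommand{\Gc}{\mathcal{G}}
\newcommand{\Lc}{\mathcal{L}}
\newcommand{\Qc}{\mathcal{Q}}
\newcommand{\Sc}{\mathcal{S}}
\newcommand{\Conf}{\mathrm{Conf}}
\newcommand{\eps}{\varepsilon}
\newcommand{\ip}[2]{\langle#1,#2\rangle}
\newcommand{\norm}[1]{\|#1\|}
\newcommand{\set}[1]{\{#1\}}

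\begin{document}

\title{Density and the Existence of Irregular Gabor Frames}
\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{Chern classes, configuration spaces, density, frames, Gabor systems,
model sets, random matrices, Riesz sequences.}
\subjclass[2020]{Primary 42C15; Secondary 46L05, 52C23, 55R80}

\begin{abstract}
The index set of a Gabor frame for $L^2(\R^d)$ has lower Beurling density at
least $1$. Conversely, a uniformly discrete set of lower density greater than
$1$ is known to carry a Gabor frame if $d=1$ or if the set is a lattice.
We show that this converse is false in every dimension $d\ge2$, and that no
larger density restores it. There are Delone sets of any prescribed uniform
density on which no window in $L^2(\R^d)$ generates a frame, and on which no
$d-1$ windows together do so. The obstruction is topological.

We also prove two positive results. The converse holds for every uniformly
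discrete set if $q$ windows are used for signals with $q$ components and $q$ is
large. It holds with a single Schwartz window for quasicrystals: a non-rational
regular model set carries such a frame if and only if its density exceeds $1$.
This applies to all but countably many dilates of any regular model set.
Each result has a counterpart for Riesz sequences.
\end{abstract}

\maketitle

\section{Introduction}

The density of the index set is the most basic invariant of a Gabor system.
If the time-frequency shifts of a window $g\in L^2(\R^d)$ along a set
$\Lambda\subset\R^{2d}$ form a frame, then the lower Beurling density
$D^-(\Lambda)$ is at least $1$. This is the Density Theorem \cite{RS95},
\cite{CDH99}. Balan, Casazza, Heil, and Landau traced it to an identity between
density and overcompleteness \cite{BCHL06a}, \cite{BCHL06b}, and predicted that
density in excess of $1$ is a surplus, almost all of which can be removed from
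the frame. This was confirmed in \cite{BCL11} and, for windows without
localization, in \cite{BV25}. All of these results start from a frame.
We start from the set, and ask whether a surplus of points is enough to make a
frame.

\begin{quote}
\emph{If $\Lambda\subset\R^{2d}$ is uniformly discrete and $D^-(\Lambda)>1$,
does some window $g\in L^2(\R^d)$ generate a Gabor frame on $\Lambda$?}
\end{quote}

The answer is yes for $d=1$, where the Gaussian always works \cite{Lyu92},
\cite{SW92}. It is also yes for lattices in any dimension \cite{HW01},
\cite{Bek04}. To our knowledge the general question has been open, even with
$1$ replaced by a large constant. The window may depend on $\Lambda$ and need
have no smoothness or decay, so the failure of a particular window says nothing
about it.

Our central result, Theorem~\ref{failure}, answers the question negatively.
For every $d\ge2$ and every $D>0$ there is a Delone set of uniform density $D$
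that carries no Gabor frame. Thus in dimensions $d\ge2$ no condition on the
Beurling densities of a uniformly discrete set is sufficient for the existence
of a frame.

We then show in two ways that $1$ is nevertheless the correct threshold.

First, the obstruction disappears under stabilization. If $\Lambda$ is uniformly
discrete and $D^-(\Lambda)>1$, then for all large $q$ there are $q$ Schwartz
windows that generate a frame for $L^2(\R^d,\C^q)$ on $\Lambda$
(Theorem~\ref{stable}). Such a system has one window for each copy of
$L^2(\R^d)$, so its redundancy is that of a single-window system on $\Lambda$.

Second, for quasicrystals the stabilization can be undone. A regular model set
that is non-rational, in a sense extending the usual one for lattices, carries
a Gabor frame with one Schwartz window if and only if its density exceeds $1$
(Theorem~\ref{modelthm}). The frame bounds can be taken to depend on the density
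alone.

The next subsection describes the results and their sources more closely.
Section~\ref{setsec} introduces the point sets that we use, and
Section~\ref{mainsec} contains the main theorems.

\subsection{Outline}

\subsubsection{Sets That Carry No Gabor Frame}

Our examples are the \emph{cluster sets} of Section~\ref{clustersec}.
Each point of a lattice is replaced by a cluster of $k$ separated points, whose
shape varies from site to site in a fixed compact family. A frame on a generic
cluster set remains a frame when the shapes are changed at will.
Theorem~\ref{clusterthm} shows that for $d\ge2$ this forces the underlying
lattice to have density at least $1$, however large the prime $k$ is.
In effect, a whole cluster counts as one point. The Borsuk--Ulam theorem gives a
first indication of the reason. A continuous complex function on $\R^{2d}$ takes
equal values at two antipodal points of every sphere if $d\ge2$, but it need not
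if $d=1$.

The argument applies to $r$ windows in $L^2(\R^d,\C^p)$. Counting dimensions
suggests that frames should exist when $rD>p$ and Riesz sequences when $rD<p$.
We find sets of density $D$ with
\begin{equation}\label{thresholds}
\begin{aligned}
&\text{no frames,} &&\text{if } (r-d+1)\,D<p,\\
&\text{no Riesz sequences with windows in }M^1, &&\text{if } (r+d-1)\,D>p.
\end{aligned}
\end{equation}

The closest earlier result is due to de Dios Pont, Liehr, and Taylor
\cite{DLT26}, who found rational lattices of density greater than $1$ that admit
no frame with a Schwartz window. Caragea and Pfander \cite{CP26} classified
these lattices. That obstruction is also topological, but it concerns the
regularity of the window: the lattices in question do carry frames with $L^2$
windows, and their density is at most $d$.

Our proof combines three known ideas. Frame bounds pass to weak limits of
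translates, as in Beurling's work on sampling. Characteristic classes of
configuration spaces obstruct interpolation, as in the theory of $k$-regular
maps \cite{CH78}, \cite{BCLZ16}. Finally, such obstructions add up over products
of spaces, as in the $C^*$-algebraic examples of Villadsen \cite{Vil98} and of
Giol and Kerr \cite{GK10}.

\subsubsection{Existence of Frames}

Regular windows exist on every non-rational lattice of density greater than
$1$. This was deduced from Rieffel's comparison theory for noncommutative tori
\cite{Rie88}; see \cite{JL20}, \cite{BEV22}, \cite{ETV25}. For quasicrystals,
Kreisel \cite{Kre16} constructed multi-window frames. Liu, Ma, and Zheng
\cite{LMZ26} reached every density above $1$ for repetitive aperiodic Delone
sets of finite local complexity, by partitioning the set and using a different
window on each piece. As they explain, their method does not produce a single
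window, since it lets the window at $\lambda$ depend on the pattern around
$\lambda$.

We avoid this dependence by working only with linear combinations of synthesis
operators of genuine Gabor systems. Lemma~\ref{averaging} expresses the density
through finitely many such operators. In Section~\ref{stablesec} we combine
them with random matrix coefficients, using a theorem of Haagerup and
Thorbj{\o}rnsen \cite{HT99} that is recalled in Appendix~\ref{appendix}.
In Section~\ref{modelframesec} we replace the matrices by polynomials in two
time-frequency shifts that almost preserve the model set but do not commute
with each other. This step is inspired by the approximately central matrix
units of Blackadar, Kumjian, and R{\o}rdam \cite{BKR92}.

\subsection{General Notation}

Throughout, $n=2d$. We write $B(y,R)$ for an open ball in $\R^n$, $|E|$ for
Lebesgue measure, and $\#E$ for cardinality. A set is \emph{uniformly discrete}
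if the distances between its points are bounded below, \emph{relatively dense}
if it meets all balls of some fixed radius, and \emph{Delone} if it is both.
The orthogonal projection onto a subspace $U$ is $P_U$. In operator
inequalities, a scalar or a function stands for the operator of multiplication
by it.

\subsection{Notation for Gabor Systems}

For $z=(x,\omega)\in\R^n$ let
$W_zf(t)=e^{-\pi ix\cdot\omega}e^{2\pi i\omega\cdot t}f(t-x)$.
With the symplectic form $[z,z']=\omega\cdot x'-\omega'\cdot x$, we have
\begin{equation}\label{weyl}
W_zW_{z'}=e^{\pi i[z,z']}\,W_{z+z'}=e^{2\pi i[z,z']}\,W_{z'}W_z.
\end{equation}
Let $\varphi(t)=2^{d/4}e^{-\pi|t|^2}$. The finite linear span of the functions
$W_z\varphi$ is a subspace $\Sc_0$ of the Schwartz class $\Sc$.
Moyal's identity states that
\begin{equation}\label{moyal}
\int_{\R^n}|\ip{f}{W_z\varphi}|^2\,dz=\norm{f}^2,\qquad f\in L^2(\R^d).
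\end{equation}

The operators $W_z$ act componentwise on $H_p=L^2(\R^d,\C^p)$. Windows
$g=(g_1,\dots,g_r)\in H_p^r$ and a set $\Lambda\subset\R^n$ determine the Gabor
system
$$\Gc(g,\Lambda)=\set{W_\lambda g_j:\lambda\in\Lambda,\ 1\le j\le r}.$$
Ordinary Gabor systems are the case $r=p=1$. A sequence $\set{f_i}$ is a
\emph{frame} with bounds $A,B>0$ if
$A\norm{f}^2\le\sum|\ip{f}{f_i}|^2\le B\norm{f}^2$ for all $f$, and a
\emph{Riesz sequence} with these bounds if
$A\norm{c}^2\le\norm{\sum c_if_i}^2\le B\norm{c}^2$ for all finite sequences $c$.

We use the following standard facts, in which $M^1\supset\Sc$ is Feichtinger's
algebra; see \cite[Chaps.~6, 11, 12]{Gro01} and \cite{BCHL06b}.

\begin{enumerate}
\item[(F1)] Each $W_z$ is an isometry of $M^1$, and $z\mapsto W_zh$ is
continuous into $M^1$ for each $h\in M^1$.
\item[(F2)] Let $h\in M^1$ and $f\in L^2(\R^d)$. The sequence
$\bigl(\sup_{z\in m+[0,1]^n}|\ip{f}{W_zh}|\bigr)_{m\in\Z^n}$
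has $\ell^2$-norm at most $C_d\norm{h}_{M^1}\norm{f}$. If $f\in M^1$, then it
belongs to $\ell^1$.
\item[(F3)] For each $0<b<1$ there is $\psi\in\Sc$ such that $\Gc(\psi,b\Z^n)$
is a Parseval frame, i.e., a frame with $A=B=1$.
\end{enumerate}

\section{Density, Cluster Sets, and Model Sets}\label{setsec}

\subsection{Density}

It will be useful to let points count with fractional multiplicity.

\begin{definition}[Density]
A \emph{weight} on a countable set $\Gamma\subset\R^n$ is a function
$w\colon\Gamma\to[0,1]$ whose support $\set{\lambda:w(\lambda)\ne0}$ is
uniformly discrete. Its \emph{lower density} is
$$D^-(w)=\liminf_{R\to\infty}\,\inf_{y\in\R^n}\,
\frac1{|B(y,R)|}\sum_{\lambda\in\Gamma\cap B(y,R)}w(\lambda)^2.$$
The \emph{upper density} $D^+(w)$ is defined with $\limsup$ and $\sup$.
If the two agree, their common value is the \emph{uniform density} of $w$.
For the indicator function of a uniformly discrete set $\Lambda$ we obtain the
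Beurling densities $D^\pm(\Lambda)$.
\end{definition}

Given a weight $w$ and $h\in M^1$, define the synthesis operator
$$X^w_h\colon\ell^2(\Gamma)\to L^2(\R^d),\qquad
X^w_hc=\sum_{\lambda\in\Gamma}c_\lambda\,w(\lambda)\,W_\lambda h.$$
It is linear in $h$. By (F2),
\begin{equation}\label{bessel}
\norm{X^w_h}\le C\,\norm{w}_\infty\norm{h}_{M^1},
\end{equation}
where $C$ depends only on $d$ and on the separation of the support of $w$.
This estimate also holds for real $w$ of either sign.

\begin{lemma}\label{averaging}
Let finitely many weights on $\Gamma$ and $\eps>0$ be given. Then there are
$h_1,\dots,h_J\in\Sc_0$ such that each of the weights $w$ satisfies
\begin{gather}
D^-(w)-\eps\ \le\ \sum_{j=1}^JX^w_{h_j}(X^w_{h_j})^*\ \le\ D^+(w)+\eps,
\label{rowsum}\\
w^2-\eps\ \le\ \sum_{j=1}^J(X^w_{h_j})^*X^w_{h_j}\ \le\ w^2+\eps.
\label{colsum}
\end{gather}
\end{lemma}

\begin{proof}
Write $X(z)=X^w_{W_z\varphi}$ and $\gamma_R(z)=R^{-n}e^{-\pi|z|^2/R^2}$. Then
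$$\int\norm{X(z)^*f}^2\gamma_R(z)\,dz=\int m_R(y)\,|\ip{f}{W_y\varphi}|^2\,dy,
\qquad m_R(y)=\sum_\lambda w(\lambda)^2\gamma_R(y-\lambda).$$
Since $\gamma_1$ is radial, decreasing, and bounded, there is a probability
measure $\mu$ on $(0,\infty)$ with $\int t^{-n}\,d\mu(t)<\infty$ such that
$\gamma_R=\int|B(0,Rt)|^{-1}1_{B(0,Rt)}\,d\mu(t)$ for all $R$. A ball of radius
$\rho$ contains $O(1+\rho^n)$ points of the support of $w$. Fatou's lemma and
its dominated reverse form therefore give
$D^-(w)-\eps/2\le m_R\le D^+(w)+\eps/2$ on $\R^n$ for large $R$.
By \eqref{moyal}, the operator $\int X(z)X(z)^*\gamma_R(z)\,dz$ obeys the same
bounds.

By \eqref{weyl}, the $(\lambda',\lambda)$ entry of
$\int X(z)^*X(z)\gamma_R(z)\,dz$ is
$$w(\lambda)w(\lambda')\,\ip{W_\lambda\varphi}{W_{\lambda'}\varphi}
\int e^{2\pi i[\lambda-\lambda',z]}\gamma_R(z)\,dz,$$
and the last integral equals $e^{-\pi R^2|\lambda-\lambda'|^2}$. The diagonal is
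$w^2$. By Schur's test and uniform discreteness, the off-diagonal part has norm
at most $\eps/2$ for large $R$.

Fix an $R$ that is large enough for all of the weights. By (F1) and
\eqref{bessel}, $X(z)$ is bounded and norm-continuous in $z$. We can therefore
replace $\gamma_R(z)\,dz$ by a finitely supported probability measure
$\sum_jt_j\delta_{z_j}$, changing each of the finitely many integrals by at most
$\eps/2$ in norm. Take $h_j=t_j^{1/2}W_{z_j}\varphi$.
\end{proof}

\subsection{Cluster Sets}\label{clustersec}

Let $k$ be an odd prime, and let $\Conf_k$ be the space of ordered $k$-tuples of
distinct points of $B(0,\frac14)\subset\R^n$. The group $\Z_k$ acts freely on it
by cyclic permutation. For small $\delta>0$,
$$K_{k,\delta}=\bigl\{(\xi_1,\dots,\xi_k):|\xi_i|\le\tfrac14-\delta,\
|\xi_i-\xi_{i'}|\ge\delta\text{ for }i\ne i'\bigr\}$$
is a nonempty, compact, invariant subset of $\Conf_k$.

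\begin{definition}[Cluster Sets]
Let $K=K_{k,\delta}$ and $a>0$. The \emph{cluster set} with spacing $a$
determined by $x=(x_m)_{m\in\Z^n}\in K^{\Z^n}$ is
$$\Lambda_x=\set{a(m+x_{m,i}):m\in\Z^n,\ 1\le i\le k}.$$
We call $x$ \emph{transitive} if its shifts $(x_{m+l})_{m\in\Z^n}$, $l\in\Z^n$,
are dense in $K^{\Z^n}$ for the product topology.
\end{definition}

Every $\Lambda_x$ is an $a\delta$-separated Delone set of uniform density
$k/a^n$. Transitive points exist: if the $x_m$ are independent, with a common
distribution of full support in $K$, then $x$ is transitive almost surely.

\begin{lemma}\label{hull}
Let $x$ be transitive and $g\in H_p^r$. If $\Gc(g,\Lambda_x)$ is a frame for
$H_p$, or a Riesz sequence, with bounds $A,B$, then so is $\Gc(g,\Lambda_y)$ for
every $y\in K^{\Z^n}$.
\end{lemma}

\begin{proof}
Shifting $x$ translates $\Lambda_x$. By \eqref{weyl}, this changes the Gabor
system only by a unitary operator and unimodular factors. So the conclusion
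holds for a dense set of $y$.

For a Riesz sequence it now suffices to note that each finite linear combination
depends continuously on $y$. For a frame, take $f\in H_p$ with Schwartz
components. Apply (F2) with the components of $f$ in the role of $h$, and those
of $g_j$ in the role of the $L^2$ function. This shows that the series
$$\sum_{m,i,j}|\ip{f}{W_{a(m+y_{m,i})}g_j}|^2$$
converges uniformly in $y$, so its sum is continuous in $y$. Hence for every $y$
the frame inequalities hold on a dense subspace, and therefore on $H_p$.
\end{proof}

\subsection{Model Sets}

A \emph{cut-and-project scheme} consists of a second countable locally compact
abelian group $G$ and a lattice (a discrete cocompact subgroup)
$\Lc\subset\R^n\times G$ that projects injectively to $\R^n$ and densely to $G$.
We write $\Lc=\set{(\lambda,\lambda^*):\lambda\in\Gamma}$, where $\Gamma$ is a
countable subgroup of $\R^n$.

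\begin{definition}[Model Sets]
Let $\Omega\subset G$ be relatively compact, with nonempty interior and with
boundary of Haar measure zero. Then
$\Lambda=\set{\lambda\in\Gamma:\lambda^*\in\Omega}$ is a
\emph{regular model set}.
\end{definition}

For compact $E\subset G$, the set $\set{\lambda:\lambda^*\in E}$ is uniformly
discrete. Normalize Haar measure so that $\Lc$ has covolume $1$. If $v=1_\Omega$,
or if $v\in C_c(G)$ and $0\le v\le1$, then the weight $w(\lambda)=v(\lambda^*)$
has uniform density $\int_Gv^2$. This is the uniform distribution theorem for
model sets \cite{Sch98}.

Let $\Gamma^\circ$ be the group of all $z\in\R^n$ for which there is a character
$\chi_z\in\widehat G$ with
\begin{equation}\label{adjoint}
e^{2\pi i[\lambda,z]}=\chi_z(\lambda^*),\qquad\lambda\in\Gamma.
\end{equation}
The character is unique. The pairs $(z,\chi_z)$ form a lattice $\Lc^\circ$ in
$\R^n\times\widehat G$, since up to a linear change of the variable $z$ they
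form the annihilator of $\Lc$.

\begin{definition}[Non-rationality]
A sequence of pairs $(z_\nu,\ell_\nu)\in\Gamma^\circ\times\Gamma$ is
\emph{central} if
$$z_\nu-\ell_\nu\to0,\qquad\ell_\nu^*\to0,\qquad
\chi_{z_\nu}\to1\text{ uniformly on compact sets}.$$
The scheme, and each of its model sets, is \emph{non-rational} if there is a
central sequence with $z_\nu\ne\ell_\nu$ for all $\nu$.
\end{definition}

\begin{example}[Lattices]
If $G=\set{0}$, then $\Lambda=\Gamma$ is a lattice and $\Gamma^\circ$ is its
adjoint lattice. Non-rationality means that $\Gamma+\Gamma^\circ$ is not
discrete. This is equivalent to the usual condition that $[\lambda,\lambda']$ be
irrational for some $\lambda,\lambda'\in\Gamma$.
\end{example}

\begin{lemma}\label{central}
Let a cut-and-project scheme be given.
\begin{enumerate}
\item[(a)] If $\Gamma\cap\Gamma^\circ$ is not relatively dense, then the scheme
is non-rational.
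\item[(b)] If $\Lambda$ is a regular model set, then $t\Lambda$ is non-rational
for all but countably many $t>0$.
\item[(c)] If the scheme is non-rational and $\theta\in\R$, then there are
central sequences $(z_\nu,\ell_\nu)$ and $(z'_\nu,\ell'_\nu)$ such that
$$e^{2\pi i[z_\nu,z'_\nu]}\to e^{2\pi i\theta}
\qquad\text{and}\qquad
e^{-2\pi i[\ell_\nu,\ell'_\nu]}\to e^{2\pi i\theta}.$$
\end{enumerate}
\end{lemma}

\begin{proof}
Let $G'=\R^n\times G\times\widehat G$, written additively. For an open
neighborhood $O$ of $0$ in $G'$, set
$$Z_O=\set{z\in\Gamma^\circ:(z-\ell,\ell^*,\chi_z)\in O
\text{ for some }\ell\in\Gamma}.$$
We claim that $Z_O$ is relatively dense. The points $(z,z-\ell,\ell^*,\chi_z)$
form a lattice $\Lc'$ in $\R^n\times G'$, the image of $\Lc\times\Lc^\circ$
under an isomorphism of the ambient groups. In the compact group
$(\R^n\times G')/\Lc'$, the closure of the image of $\R^n\times\set0$ is covered
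by the images of finitely many sets $B(y_i,1)\times(-O)$. So for each $y\in\R^n$
there is a point $(z,u)\in\Lc'$ with $u\in O$ and $|y-z|<1+\max_i|y_i|$.
This proves the claim. Fix a decreasing neighborhood base $(O_\nu)$ at $0$.

(a) Choose $z_\nu\in Z_{O_\nu}\setminus\Gamma$, together with a corresponding
$\ell_\nu$.

(b) Dilation by $t$ replaces $\Gamma$ and $\Gamma^\circ$ by $t\Gamma$ and
$t^{-1}\Gamma^\circ$. If these groups share a nonzero point, then
$t^2=|z|/|\ell|$ for some nonzero $z\in\Gamma^\circ$ and $\ell\in\Gamma$.
For all other $t$, part~(a) applies.

(c) Choose $R_\nu$ so that $Z_{O_\nu}$ meets every ball of radius $R_\nu$.
Passing to a subsequence, we have a central sequence for which
$\eta_\nu=z_\nu-\ell_\nu$ satisfies $0<|\eta_\nu|\le1/(\nu R_\nu)$. The linear
functional $[\eta_\nu,\cdot\,]$ is nonzero and has norm $|\eta_\nu|$. It takes
the value $\theta$ somewhere, so some $z'_\nu\in Z_{O_\nu}$ satisfies
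$|[\eta_\nu,z'_\nu]-\theta|\le1/\nu$. Let $\ell'_\nu$ correspond to $z'_\nu$,
and put $\eta'_\nu=z'_\nu-\ell'_\nu$. By \eqref{adjoint},
\begin{align*}
e^{2\pi i[z_\nu,z'_\nu]}
&=\chi_{z'_\nu}(\ell_\nu^*)\,e^{2\pi i[\eta_\nu,z'_\nu]}\to e^{2\pi i\theta},\\
e^{2\pi i([z_\nu,z'_\nu]+[\ell_\nu,\ell'_\nu])}
&=\chi_{z'_\nu}(\ell_\nu^*)\,\overline{\chi_{z_\nu}((\ell'_\nu)^*)}\,
e^{2\pi i[\eta_\nu,\eta'_\nu]}\to1.\qedhere
\end{align*}
\end{proof}

\begin{example}
Let $\Gamma=\Z[\sqrt2]^n$ and $G=\R^n$, and let $\lambda^*$ be the coordinatewise
Galois conjugate of $\lambda$. Then $\Gamma^\circ=(2\sqrt2)^{-1}\Gamma$.
For every choice of $\Omega$, Lemma~\ref{central}(a) shows that $t\Lambda$ is
non-rational whenever $t^2\notin\Q(\sqrt2)$.
\end{example}

\section{Density and Existence}\label{mainsec}

\subsection{A Dimension Count for Clusters}

Cohomology in this subsection has coefficients in the field $\F_k$. We need one
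fact about configuration spaces, which goes back to Cohen and Lusk \cite{CL76};
see \cite[Thm.~6.1]{BLZ15}. It applies to $\Conf_k$ because a ball is
homeomorphic to $\R^n$.

\begin{theorem}\label{cohenlusk}
The classifying map of the covering $\Conf_k\to\Conf_k/\Z_k$ induces an
injection $H^j(B\Z_k)\to H^j(\Conf_k/\Z_k)$ for all $j\le(n-1)(k-1)$.
\end{theorem}

Index the coordinates of $\C^{Mkr}$ by triples $(m,i,j)$. The group $\Z_k^M$
acts on $K^M$ and on $\C^{Mkr}$ by permuting the index $i$ cyclically, separately
for each $m$. It acts trivially on the space $U$ below. A family of linear maps
$(L_y)_{y\in K^M}$ is \emph{equivariant} if $L_{\sigma y}\,\sigma=\sigma L_y$
for all $\sigma\in\Z_k^M$.

\begin{proposition}\label{count}
Let $d\ge2$ and let $k$ be an odd prime. There is $\delta>0$ such that
$K=K_{k,\delta}$ has the following properties, for all $M\ge1$, all
$1\le r\le k-d+1$, and all finite-dimensional complex vector spaces $U$.
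Put $s=\min\set{r,d-1}$.
\begin{enumerate}
\item[(a)] If there is a continuous equivariant family of injective linear maps
$L_y\colon U\to\C^{Mkr}$, then $\dim U\le M\bigl(rk-s(k-1)\bigr)$.
\item[(b)] If there is a continuous equivariant family of injective linear maps
$L_y\colon\C^{Mkr}\to U$, then $\dim U\ge M\bigl(rk+(d-1)(k-1)\bigr)$.
\end{enumerate}
\end{proposition}

\begin{proof}
A faithful character of $\Z_k$ defines a complex line bundle $\zeta$ over
$\Conf_k/\Z_k$. Let $t$ be its first Chern class mod $k$, and let
$\tau=t^{k-1}$. The class $t$ is pulled back from the polynomial generator in
$H^2(B\Z_k)$. Since $2(d-1)(k-1)\le(n-1)(k-1)$, Theorem~\ref{cohenlusk} gives
$\tau^{d-1}\ne0$. Thus $\tau^{d-1}$ pairs nontrivially with a singular cycle.
The cycle has compact support, so it lies in $\bar K=K_{k,\delta}/\Z_k$ for small
$\delta$. With this choice, $\tau^{d-1}\ne0$ in $H^*(\bar K)$.

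The regular representation $\C^k$ of $\Z_k$ defines the bundle
$\bigoplus_{l=0}^{k-1}\zeta^{\otimes l}$ over $\bar K$. Its total Chern class
mod $k$ is $\prod_{l=0}^{k-1}(1+lt)=1-\tau$. Hence the bundle
$E=(K^M\times\C^{Mkr})/\Z_k^M$ over $\bar K^M$ has rank $Mkr$ and total Chern
class
$$c(E)=\prod_{m=1}^M(1-\tau_m)^r,$$
where $\tau_m$ is the pullback of $\tau$ from the $m$th factor. By the
K\"unneth theorem, the nonzero monomials in $\tau_1,\dots,\tau_M$ are linearly
independent, and $(\tau_1\cdots\tau_M)^l\ne0$ for $l\le d-1$.

(a) The maps $L_y$ embed the trivial bundle with fiber $U$ into $E$. The
quotient has rank $Mkr-\dim U$ and total Chern class $c(E)$. The coefficient of
$(\tau_1\cdots\tau_M)^s$ in $c(E)$ is $\pm\binom rs^M$, which is nonzero mod $k$
because $r<k$. So the Chern class of the quotient with index $Ms(k-1)$ is
nonzero. Chern classes vanish above the rank, and therefore
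$Mkr-\dim U\ge Ms(k-1)$.

(b) Now $E$ embeds into the trivial bundle. The quotient has rank $\dim U-Mkr$
and total Chern class $\prod_m(1-\tau_m)^{-r}$. The coefficient of
$(\tau_1\cdots\tau_M)^{d-1}$ is $\binom{r+d-2}{d-1}^M$, which is nonzero mod $k$
because $r+d-2<k$. Hence $\dim U-Mkr\ge M(d-1)(k-1)$.
\end{proof}

\subsection{Sets That Carry No Gabor Frame}

Proofs of the Density Theorem compare the number of points in a large box with
the dimension of a space of functions concentrated there. For cluster sets we
can make this comparison through Proposition~\ref{count}.

\begin{theorem}[Density Theorem for Cluster Sets]\label{clusterthm}
Let $d$, $k$, $K$, $r$, and $s$ be as in Proposition~\ref{count}. Let
$x\in K^{\Z^n}$ be transitive, let $\Lambda_x$ have spacing $a$ and density
$D=k/a^n$, and let $g\in H_p^r$.
\begin{enumerate}
\item[(a)] If $\Gc(g,\Lambda_x)$ is a frame for $H_p$, then
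$$p\le D\,\Bigl(r-s+\frac sk\Bigr).$$
\item[(b)] If $\Gc(g,\Lambda_x)$ is a Riesz sequence and the components of the
windows lie in $M^1$, then
$$p\ge D\,\Bigl(r+d-1-\frac{d-1}k\Bigr).$$
\end{enumerate}
\end{theorem}

\begin{proof}
Let $A,B$ be the frame or Riesz bounds. For $N\ge1$ let
$I_N=\set{m\in\Z^n:|m|_\infty\le N}$ and $M=\#I_N=(2N+1)^n$. We vary the clusters
indexed by $I_N$ and keep the others fixed. For $y\in K^{I_N}=K^M$, put
$\lambda_{m,i}(y)=a(m+y_{m,i})$, and let
$$\Lambda^{\mathrm{out}}=\set{a(m+x_{m,i}):m\notin I_N,\ 1\le i\le k}.$$
By Lemma~\ref{hull}, the Gabor system on
$\set{\lambda_{m,i}(y)}\cup\Lambda^{\mathrm{out}}$ has bounds $A,B$ for every
$y$. Let $e_1,\dots,e_p$ be the standard basis of $\C^p$.

\medskip
(a) Define a positive operator $T\le B$ on $H_p$ by
$$\ip{Tf}{f}=\sum_{\lambda\in\Lambda^{\mathrm{out}}}\sum_{j=1}^r
|\ip{f}{W_\lambda g_j}|^2,$$
and let $U$ be its spectral subspace for the interval $[0,A/2]$. Neither $T$ nor
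$U$ depends on $y$. The maps
$$L_y\colon U\to\C^{Mkr},\qquad
L_yf=\bigl(\ip{f}{W_{\lambda_{m,i}(y)}g_j}\bigr)_{m,i,j},$$
form a continuous equivariant family. They are injective, since
$$\norm{L_yf}^2\ge A\norm f^2-\ip{Tf}{f}\ge\tfrac A2\norm f^2,\qquad f\in U.$$
In particular $U$ is finite-dimensional, and Proposition~\ref{count}(a) gives
\begin{equation}\label{upperdim}
\dim U\le(2N+1)^n\bigl(rk-s(k-1)\bigr).
\end{equation}

For a lower estimate, the spectral theorem gives
$\norm f^2\le\norm{P_Uf}^2+\frac2A\ip{Tf}{f}$ for all $f\in H_p$. Take
$f=W_z\varphi\,e_\alpha$, sum over $\alpha=1,\dots,p$, and integrate over $z$ in
the cube $\Delta_N=[-aN,aN]^n$. Applying \eqref{moyal} to an orthonormal basis of
$U$ shows that the first term on the right contributes at most $\dim U$. Thus
\begin{equation}\label{lowerdim}
p\,(2aN)^n\le\dim U+\frac2A\int_{\R^n}F(z)\,
\#\bigl(\Lambda^{\mathrm{out}}\cap(\Delta_N-z)\bigr)\,dz,
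\end{equation}
where $F(z)=\sum_{\alpha,j}|\ip{W_z\varphi\,e_\alpha}{g_j}|^2$. By \eqref{moyal}
again, $F$ is integrable.

The cardinality in \eqref{lowerdim} is $O(N^n)$ uniformly in $z$. Since
$\Lambda^{\mathrm{out}}$ does not meet $\Delta_N$, it is $O(N^{n-1})$ for each
fixed $z$. By dominated convergence the integral is $o(N^n)$. Combining
\eqref{upperdim} with \eqref{lowerdim} and letting $N\to\infty$, we obtain
$pa^n\le rk-s(k-1)$. This is the assertion, because $a^n=k/D$.

\medskip
(b) Fix $0<b<1$ and take $\psi$ from (F3). The functions
$\psi_{\mu,\alpha}=W_\mu\psi\,e_\alpha$, $\mu\in b\Z^n$, form a Parseval frame
for $H_p$. For $R>a$, let $U$ be the span of those with $|\mu|_\infty\le aN+R$.
Given $y\in K^M$ and $c\in\C^{Mkr}$, put
$f=\sum c_{m,i,j}W_{\lambda_{m,i}(y)}g_j$. Then
$$\norm{f-P_Uf}^2\le\sum_{|\mu|_\infty>aN+R}\,\sum_\alpha
|\ip{f}{\psi_{\mu,\alpha}}|^2.$$
Only entries $\ip{W_\lambda g_j}{\psi_{\mu,\alpha}}$ with $|\lambda-\mu|\ge R-a$
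enter the right side. By the $\ell^1$ statement in (F2) and Schur's test, the
right side is at most $\kappa(R)\norm c^2$, where $\kappa(R)$ does not depend on
$N$ or $y$ and tends to $0$ as $R\to\infty$.

Fix $R$ with $\kappa(R)<A$. Since $\norm f^2\ge A\norm c^2$, the maps
$L_yc=P_Uf$ are injective. They are also continuous in $y$ and equivariant, so
Proposition~\ref{count}(b) gives
$$(2N+1)^n\bigl(rk+(d-1)(k-1)\bigr)\le\dim U
\le p\,\Bigl(\frac{2(aN+R)}b+1\Bigr)^n.$$
Letting $N\to\infty$ and then $b\to1$ yields $rk+(d-1)(k-1)\le pa^n$.
\end{proof}

\begin{theorem}[Failure of the Converse]\label{failure}
Let $d\ge2$ and $D>0$, and let $r,p$ be positive integers. Then there is a
Delone set $\Lambda\subset\R^{2d}$ of uniform density $D$ with the following
properties.
\begin{enumerate}
\item[(a)] If $(r-d+1)D<p$, then no $r$ windows in $H_p$ generate a frame for
$H_p$ on $\Lambda$.
\item[(b)] If $(r+d-1)D>p$, then no $r$ windows in $H_p$ with components in
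$M^1$ generate a Riesz sequence on $\Lambda$.
\end{enumerate}
In particular, for every $D>0$ there is a Delone set of uniform density $D$ on
which no window in $L^2(\R^d)$, and no collection of $d-1$ such windows,
generates a frame for $L^2(\R^d)$.
\end{theorem}

\begin{proof}
We have $r-s=\max\set{r-d+1,0}$, so the hypothesis of~(a) says that $(r-s)D<p$.
Choose an odd prime $k\ge r+d-1$ so large that each hypothesis, if it holds,
contradicts the corresponding inequality of Theorem~\ref{clusterthm}. Let
$\Lambda=\Lambda_x$, with $x$ transitive and $a=(k/D)^{1/n}$. For the last
statement take $r=d-1$ and $p=1$, and note that some windows may be zero.
\end{proof}

\subsection{The Stable Converse}\label{stablesec}

When $r=p$ is large, both thresholds in \eqref{thresholds} are close to $D=1$.
We now show that for a fixed set no other obstruction remains. We work with
weights, because they are needed for model sets. Let $M_q$ denote the algebra of
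complex $q\times q$ matrices.

\begin{proposition}\label{matrixwindows}
Let finitely many weights on $\Gamma$ and $\eps>0$ be given. Then there are
$h_1,\dots,h_J\in\Sc_0$ and $q_0$ with the following property. For every
$q\ge q_0$ there are $Y_1,\dots,Y_J\in M_q$ such that, for each of the weights
$w$, the operator $\X=\sum_jX^w_{h_j}\otimes Y_j$ satisfies:
\begin{enumerate}
\item[(a)] $\X^*\X\le(\sqrt{D^+(w)}+1)^2+\eps$;
\item[(b)] $\X\X^*\ge(\sqrt{D^-(w)}-1)^2-\eps$, if $D^-(w)>1$;
\item[(c)] $\X^*\X+5(1-w^2)\ge(1-\sqrt{D^+(w)})^2-\eps$, if $D^+(w)<1$.
\end{enumerate}
\end{proposition}

\begin{proof}
Apply Lemma~\ref{averaging} with a sufficiently small $\eps'>0$, and write
$X_j=X^w_{h_j}$. Let $Y_1,Y_2,\dots$ be independent Gaussian $q\times q$
matrices, as in Appendix~\ref{appendix}. It suffices to show that for each
weight, each statement holds almost surely for all large $q$. We use
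Corollary~\ref{htcor} three times. Its exactness hypothesis is supplied each
time by Lemma~\ref{exact}, and its other hypotheses by \eqref{rowsum} and
\eqref{colsum}.

(a) Use Corollary~\ref{htcor}(a) with $a_j=X_j$, $\alpha=1+\eps'$, and
$\beta=D^+(w)+\eps'$.

(b) Use Corollary~\ref{htcor}(b) with $a_j=X_j^*$, $\alpha=D^-(w)-\eps'$, and
$\beta=1+\eps'$, and with the matrices $Y_j^*$, which have the same distribution
as the $Y_j$.

(c) Let $\alpha=1-\eps'$ and $\beta=D^+(w)+\eps'$, and choose an integer
$J'\ge1/\beta$. We define operators $a_1,\dots,a_{J+J'}$ from $\ell^2(\Gamma)$
to $L^2(\R^d)\oplus\ell^2(\Gamma)^{J'}$. For $j\le J$ let $a_j=X_j$, mapping into
$L^2(\R^d)$. For $i\le J'$ let $a_{J+i}$ be multiplication by
$((1-w^2)/J')^{1/2}$, mapping into the $i$th copy of $\ell^2(\Gamma)$. Then
$\sum a_j^*a_j\ge\alpha$ and $\sum a_ja_j^*\le\beta$. Since the summands of the
target space are orthogonal, $S_q=\sum a_j\otimes Y_j$ satisfies
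$$S_q^*S_q=\X^*\X+(1-w^2)\otimes\frac1{J'}\sum_{i=1}^{J'}Y_{J+i}^*Y_{J+i}.$$
By the scalar case of Corollary~\ref{htcor}(a), almost surely
$\norm{Y_{J+i}}^2\le5$ for large $q$. Now apply Corollary~\ref{htcor}(b).
\end{proof}

\begin{theorem}[Stable Converse]\label{stable}
Let $\Lambda\subset\R^{2d}$ be uniformly discrete. For all sufficiently large
$q$ there are windows $g=(g_1,\dots,g_q)$ in $L^2(\R^d,\C^q)$, with components in
$\Sc_0$, such that the following statements hold.
\begin{enumerate}
\item[(a)] If $D^-(\Lambda)>1$, then $\Gc(g,\Lambda)$ is a frame for
$L^2(\R^d,\C^q)$.
\item[(b)] If $D^+(\Lambda)<1$, then $\Gc(g,\Lambda)$ is a Riesz sequence.
\end{enumerate}
\end{theorem}

\begin{proof}
Apply Proposition~\ref{matrixwindows} with $\Gamma=\Lambda$, $w=1$, and $\eps$
small. Set $g_i=\sum_jh_j\otimes Y_je_i$. Then
$\X(\delta_\lambda\otimes e_i)=W_\lambda g_i$, so $\X$ is the synthesis operator
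of $\Gc(g,\Lambda)$.
\end{proof}

\subsection{Gabor Frames on Model Sets}\label{modelframesec}

For irrational $\theta$, let $A_\theta$ be the universal $C^*$-algebra generated
by unitaries $u,u'$ with $uu'=e^{2\pi i\theta}u'u$. By Elliott and Evans
\cite{EE93}, it is an inductive limit, with unital maps, of algebras
$M_q(C(\mathbf T))\oplus M_{q'}(C(\mathbf T))$ in which $q,q'\to\infty$.
We need only the consequence that there are unital $*$-homomorphisms
$M_q\oplus M_{q'}\to A_\theta$ with $q$ and $q'$ both arbitrarily large.

\begin{theorem}[Density Theorem for Model Sets]\label{modelthm}
Let $\Lambda\subset\R^{2d}$ be a non-rational regular model set of density $D$.
\begin{enumerate}
\item[(a)] There is $g\in\Sc$ such that $\Gc(g,\Lambda)$ is a frame for
$L^2(\R^d)$ if and only if $D>1$.
\item[(b)] There is $g\in\Sc$ such that $\Gc(g,\Lambda)$ is a Riesz sequence if
and only if $D<1$.
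\end{enumerate}
In both cases $g$ can be chosen in $\Sc_0$, with bounds arbitrarily close to
$A_0=(\sqrt D-1)^2$ and $B_0=(\sqrt D+1)^2$.
\end{theorem}

\begin{proof}
Necessity is the non-uniform Balian--Low theorem \cite{AFK14},
\cite[Cor.~1.2]{GOR15}: for a window in $M^1$, a frame has $D^-(\Lambda)>1$ and a
Riesz sequence has $D^+(\Lambda)<1$. For sufficiency, assume that $D\ne1$ and
fix $0<\eps<A_0/3$.

\smallskip
\emph{Matrix windows}.
Choose $v_\pm\in C_c(G)$ with $0\le v_-\le1_\Omega\le v_+\le1$, and put
$w_\pm(\lambda)=v_\pm(\lambda^*)$. Since $\partial\Omega$ has measure zero, the
uniform densities of $w_\pm$ can be made as close to $D$ as we wish. Apply
Proposition~\ref{matrixwindows} to these two weights, with error $\eps/2$,
obtaining $h_1,\dots,h_J$ and $q_0$. Fix an irrational $\theta$ and a unital
$*$-homomorphism $\iota\colon\Fc\to A_\theta$, where $\Fc=M_q\oplus M_{q'}$ and
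$q,q'\ge q_0$. Taking direct sums of the matrices supplied for $q$ and for $q'$,
we find $Y_j\in\Fc$ such that $\X_\pm=\sum_jX^{w_\pm}_{h_j}\otimes Y_j$ satisfy
\begin{equation}\label{target}
\begin{aligned}
\X_+^*\X_+&\le B_0+\eps,\\
\X_-\X_-^*&\ge A_0-\eps&&\text{if }D>1,\\
\X_+^*\X_++5(1-w_+^2)&\ge A_0-\eps&&\text{if }D<1.
\end{aligned}
\end{equation}

We will find one $g\in\Sc_0$ such that \eqref{target} holds with $X_g^{w_\pm}$ in
place of $\X_\pm$ and $3\eps$ in place of $\eps$. This proves the theorem.
Indeed, $w_-\le1_\Lambda\le w_+$, so the first line then gives the upper bound
for $\Gc(g,\Lambda)$ and the second gives the lower frame bound. The third gives
the lower Riesz bound, because $1-w_+^2$ vanishes on $\Lambda$.

\smallskip
\emph{Almost central shifts}.
For $\ell\in\Gamma$ define a unitary operator on $\ell^2(\Gamma)$ by
$R_\ell\delta_\lambda=e^{\pi i[\lambda,\ell]}\delta_{\lambda+\ell}$. Then
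\begin{equation}\label{right}
R_\ell R_{\ell'}=e^{-2\pi i[\ell,\ell']}R_{\ell'}R_\ell.
\end{equation}
Let $z\in\Gamma^\circ$ and $\ell\in\Gamma$, and put $\eta=z-\ell$ and
$V_{z,\ell}=e^{-\pi i[\ell,\eta]}R_\ell$. By \eqref{weyl} and \eqref{adjoint},
$$W_\lambda W_z=\chi_z(\lambda^*)\,W_zW_\lambda
=e^{-\pi i[\ell,\eta]}e^{\pi i[\lambda,\ell]}\,W_{\lambda+\ell}W_\eta,
\qquad\lambda\in\Gamma.$$
Hence for $w=w_\pm$ and $h\in M^1$ we have
\begin{equation}\label{twoways}
X^w_{W_zh}=W_zX^w_h\,\mathrm{diag}\bigl(\chi_z(\lambda^*)\bigr)
=X^{w(\cdot-\ell)}_{W_\eta h}\,V_{z,\ell}.
\end{equation}

Now let $(z,\ell)$ run through a central sequence. Then $\chi_z(\lambda^*)\to1$
uniformly on the support of $w$, and $W_\eta h\to h$ in $M^1$. Since $v_\pm$ is
uniformly continuous and compactly supported, the weights $w(\cdot-\ell)$
converge uniformly to $w$ and are all supported in one uniformly discrete set.
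It follows from \eqref{bessel} and \eqref{twoways} that
\begin{equation}\label{almost}
\norm{X^w_{W_{z_\nu}h}-W_{z_\nu}X^w_h}\to0,\qquad
\norm{W_{z_\nu}X^w_h-X^w_hV_{z_\nu,\ell_\nu}}\to0.
\end{equation}

\smallskip
\emph{Removing the matrices}.
Regard all of these operators as operators on $L^2(\R^d)\oplus\ell^2(\Gamma)$,
extending them by zero. Let $\Ac$ be the unital $C^*$-algebra generated by the
$X^{w_\pm}_{h_j}$, multiplication by $w_+$, and the two coordinate projections.
Then \eqref{target} consists of inequalities in $\Ac\otimes\Fc$, each scalar
being read as a multiple of the appropriate coordinate projection. Let $\Qc$ be
the $C^*$-algebra of bounded sequences of operators on
$L^2(\R^d)\oplus\ell^2(\Gamma)$, modulo sequences that tend to zero in norm.
It contains $\Ac$ as constant sequences.

Take the two central sequences given by Lemma~\ref{central}(c) for our $\theta$,
and consider the unitaries in $\Qc$ represented by
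$$\bigl(W_{z_\nu}\oplus V_{z_\nu,\ell_\nu}\bigr)_\nu\qquad\text{and}\qquad
\bigl(W_{z'_\nu}\oplus V_{z'_\nu,\ell'_\nu}\bigr)_\nu.$$
By \eqref{weyl}, \eqref{right}, and Lemma~\ref{central}(c), they satisfy the
relation that defines $A_\theta$. So they are the images of $u,u'$ under a unital
$*$-homomorphism $\rho\colon A_\theta\to\Qc$. They commute with the generators of
$\Ac$, by \eqref{almost} and the uniform convergence of the shifted weights.
Being unitary, they also commute with the adjoints of the generators. Hence
$\rho(A_\theta)$ commutes with $\Ac$, and
$$\Phi\colon\Ac\otimes\Fc\to\Qc,\qquad\Phi(T\otimes Y)=\rho(\iota(Y))\,T,$$
is a $*$-homomorphism that fixes $\Ac$. Therefore $\Phi(\X_\pm)$ satisfy
\eqref{target} in $\Qc$.

Approximate each $\iota(Y_j)$ in norm by a finite sum
$p_j=\sum_{m,m'}c_{j,m,m'}u^m(u')^{m'}$. If the approximation is close enough,
then the elements $Z_\pm=\sum_j\rho(p_j)X^{w_\pm}_{h_j}$ satisfy \eqref{target}
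with $2\eps$ in place of $\eps$. Define
$$g_\nu=\sum_j\sum_{m,m'}c_{j,m,m'}\,W_{z_\nu}^mW_{z'_\nu}^{m'}h_j\ \in\ \Sc_0.$$
For fixed $m,m'$, the operator $W_{z_\nu}^mW_{z'_\nu}^{m'}$ is a unimodular
multiple of $W_{mz_\nu+m'z'_\nu}$, and the sequence
$(mz_\nu+m'z'_\nu,\,m\ell_\nu+m'\ell'_\nu)$ is central. The first limit in
\eqref{almost} thus shows that the sequence $(X^{w_\pm}_{g_\nu})_\nu$ represents
$Z_\pm$.

If a self-adjoint sequence represents a positive element of $\Qc$, then the
negative parts of its terms tend to zero in norm. Consequently, for large $\nu$
the operators $X^{w_\pm}_{g_\nu}$ satisfy \eqref{target} with $3\eps$ in place of
$\eps$, and we take $g=g_\nu$.
\end{proof}

Combining the theorem with Lemma~\ref{central}(b) gives the following.

\begin{corollary}
Let $\Lambda\subset\R^{2d}$ be any regular model set. For all but countably many
$t>0$, the set $t\Lambda$ carries a Gabor frame with a single Schwartz window if
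and only if its density exceeds $1$.
\end{corollary}

\begin{remark}
(a) Non-rationality cannot be replaced by aperiodicity in
Theorem~\ref{modelthm}. For $d\ge2$, the lattice $\Gamma=\frac12\Z\times\Z^{n-1}$
carries no frame with a Schwartz window \cite{CP26}. By \eqref{bessel}, neither
does any subset of $\Gamma$. Let $G=\R^n/\Z^n$, let
$\lambda^*=\sqrt2\,\lambda\bmod\Z^n$, and let $\Omega$ be the complement of a
small ball. The resulting subset of $\Gamma$ is an aperiodic regular model set of
density close to $2$.

(b) Our results do not characterize the sets that carry a Gabor frame. The
counterexamples use a continuum of cluster shapes, and we do not know whether
every set of finite local complexity with $D^-(\Lambda)>1$ carries a frame with
an $L^2$ window. We also do not know whether the constants $r\mp(d-1)$ in
\eqref{thresholds} are optimal.
\end{remark}

\appendix
\section{Random Matrices with Localized Coefficients}\label{appendix}

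Let $a_1,\dots,a_J$ be bounded operators from one Hilbert space to another, and
assume that the products $a_i^*a_j$ lie in an exact $C^*$-algebra. For each $q$,
let $Y_1,\dots,Y_J$ be independent $q\times q$ matrices whose entries are
independent complex Gaussian variables with mean $0$ and variance $1/q$. Put
$S_q=\sum_ja_j\otimes Y_j$. The following theorem is due to Haagerup and
Thorbj{\o}rnsen \cite[Thms.~4.5 and~8.7]{HT99}.

\begin{theorem}\label{ht}
Assume that $\sum a_ja_j^*\le1$. The following statements hold almost surely.
\begin{enumerate}
\item[(a)] If $\sum a_j^*a_j\le c$, then
$\limsup_q\norm{S_q^*S_q}\le(\sqrt c+1)^2$.
\item[(b)] If $\sum a_j^*a_j=c$ for a scalar $c\ge1$, then
$\liminf_q\,\min\mathrm{Sp}(S_q^*S_q)\ge(\sqrt c-1)^2$.
\end{enumerate}
\end{theorem}

\begin{corollary}\label{htcor}
Let $\alpha,\beta>0$, and assume that $\sum a_ja_j^*\le\beta$. The following
statements hold almost surely.
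\begin{enumerate}
\item[(a)] If $\sum a_j^*a_j\le\alpha$, then
$\limsup_q\norm{S_q^*S_q}\le(\sqrt\alpha+\sqrt\beta)^2$.
\item[(b)] If $\sum a_j^*a_j\ge\alpha>\beta$, then
$\liminf_q\,\min\mathrm{Sp}(S_q^*S_q)\ge(\sqrt\alpha-\sqrt\beta)^2$.
\end{enumerate}
\end{corollary}

\begin{proof}
Part (a) follows by scaling. For (b), let $E=\sum a_j^*a_j$, $c=\alpha/\beta$,
and $b_j=\sqrt c\,a_jE^{-1/2}$. The products $b_i^*b_j$ lie in the same exact
algebra, $\sum b_j^*b_j=c$, and $\sum b_jb_j^*\le1$. Let
$0<\kappa<(\sqrt c-1)^2$. Theorem~\ref{ht}(b), applied to the $b_j$, gives
$S_q^*S_q\ge(\kappa/c)\,E\otimes1\ge\kappa\beta$ for large $q$.
\end{proof}

Exactness is where localization enters. As in \cite{BCHL06a}, let
$\mathcal B_1(\Z^n)$ be the algebra of matrices indexed by $\Z^n$ whose $(m,m')$
entry is bounded by $\sigma_{m-m'}$ for some $\sigma\in\ell^1(\Z^n)$. Its closure
in operator norm is the reduced crossed product $\ell^\infty(\Z^n)\rtimes\Z^n$.
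This algebra is nuclear because $\Z^n$ is amenable, so all of its
$C^*$-subalgebras are exact; see \cite[Chaps.~2, 4, 5]{BO08}.

\begin{lemma}\label{exact}
Let $w$ be a weight on $\Gamma$, let $h_1,\dots,h_J\in\Sc$, and write
$X_j=X^w_{h_j}$. Then the operators $X_iX_j^*$ generate an exact $C^*$-algebra,
and so do the operators $X_i^*X_j$ together with $1-w^2$.
\end{lemma}

\begin{proof}
For $h,h'\in\Sc$, the quantity $|\ip{W_zh}{W_{z'}h'}|$ is a rapidly decreasing
function of $z-z'$. Let $T\colon L^2(\R^d)\to\ell^2(\Z^n)$ be the analysis
operator of a Parseval frame from (F3). It is an isometry, so $Z\mapsto TZT^*$ is
an injective $*$-homomorphism. The matrix of $TX_iX_j^*T^*$ is a product of two
matrices with rapid off-diagonal decay over uniformly discrete sets, so it
belongs to $\mathcal B_1(\Z^n)$. This proves the first claim.

For the second, let $\Sigma$ be the support of $w$. The operators in question
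respect the decomposition $\ell^2(\Sigma)\oplus\ell^2(\Gamma\setminus\Sigma)$ and
are scalar on the second summand. Rounding to a sufficiently fine cubic lattice
is injective on $\Sigma$, and it identifies their restrictions to
$\ell^2(\Sigma)$ with elements of $\mathcal B_1(\Z^n)$. So the algebra they
generate embeds in the nuclear algebra
$(\ell^\infty(\Z^n)\rtimes\Z^n)\oplus\C$.
\end{proof}

\end{document}
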